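\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\up}{^{\uparrow}}
\newcommand{\dn}{^{\downarrow}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathbb{K}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[A converse theorem for Arthur packets]{A converse theorem for local Arthur packets and their intersections}
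\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a symplectic or split odd special orthogonal group over $\R$ or a $p$-adic field. We prove that an irreducible representation of $G$, not assumed to be unitary, lies in the local Arthur packet of a good parity parameter $\psi$ exactly when its $\psi$-normalized intertwining operators against Speh representations have a prescribed behavior at $s=0,\pm\frac12$. We deduce a formula for the set of all local Arthur packets containing a given representation and show that this set has a unique most tempered member. In particular, this solves the intersection problem for these groups over $\R$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be $\R$ or a finite extension of $\mathbb{Q}_p$, and let $G=G_n$ be one of the split groups $\Sp_{2n}(F)$ or $\SO_{2n+1}(F)$. Put $L_F=W_F$ if $F=\R$ and $L_F=W_F\times \mathrm{SU}(2)$ otherwise. A local Arthur parameter of $G$ is a homomorphism
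\[
\psi:L_F\times\SL_2(\BC)\rightarrow\widehat{G}(\BC),\qquad \psi=\bigoplus_i\delta_i\otimes S_{b_i},
\]
where each $\delta_i$ is a bounded irreducible representation of $L_F$ and $S_b$ is the irreducible algebraic representation of dimension $b$. Arthur attached to $\psi$ a finite multi-set $\Pi_\psi$ of irreducible unitary representations, defined by endoscopic character identities (\cite{Art13}). These identities involve the whole packet at once, and they give no test for whether a single representation belongs to it. The packets also overlap. The \emph{intersection problem} is to determine
\[
\Psi(\pi)=\{\psi \ | \ \pi\in\Pi_\psi\}.
\]
We say that $\pi$ is of Arthur type if this set is nonempty.

One place where $\Psi(\pi)$ is needed is the Adams conjecture on the theta lifts of members of $\Pi_\psi$ (\cite{Ada89}). For $p$-adic symplectic groups, Baki\'c and Hanzer showed that the conjecture holds from a certain rank onward (\cite{BH22}). Hazeltine then showed that this rank does not increase when $\psi\in\Psi(\pi)$ is made more tempered, so that it is smallest at a distinguished parameter $\psi^{max}(\pi)$ (\cite{Haz24}).

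For $p$-adic $F$, algorithms for $\Psi(\pi)$ were found by Atobe (\cite{Ato23}) and by Hazeltine, Liu and Lo (\cite{HLL22}, and \cite{HLL26} for even orthogonal groups). The latter authors also constructed $\psi^{max}(\pi)$. These works rest on M{\oe}glin's construction of the packets by Jacquet modules (\cite{Moe11}; see also \cite{Xu21}). For $F=\R$, M{\oe}glin and Renard described the packets by cohomological induction (\cite{MR20}). At singular infinitesimal character the induced modules may vanish or decompose, and their description does not tell when two of them share a constituent. The set $\Psi(\pi)$ has been computed for special classes, such as scalar highest weight modules (\cite{MR21}; see \cite{Hor25} for unitary groups).

In this article we give one membership test which is valid over all of these fields. A \emph{block} is an irreducible self-dual representation $u=\delta\otimes S_b$, which we identify with the corresponding Speh representation of a general linear group. A block is \emph{good} if it has the same type (orthogonal or symplectic) as $\widehat G$, and \emph{bad} otherwise. A parameter is of \emph{good parity} if it is a sum of good blocks. The general case reduces to this one (\S\ref{sec reduction}). For any irreducible representation $\pi$ of $G$, let
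\[
N_\psi(s,u,\pi):u|\cdot|^s\rtimes\pi\rightarrow u|\cdot|^{-s}\rtimes\pi
\]
be the standard intertwining operator, normalized by the local factors of $\psi$ (\S\ref{sec operators}). Our main result is the following.

\begin{thm}\label{thm main}
Let $\psi$ be a local Arthur parameter of $G$ of good parity and let $\pi$ be an irreducible admissible representation of $G$. Then $\pi\in\Pi_\psi$ if and only if the following conditions hold.
\begin{enumerate}
\item For every good block $w$, the operator $N_\psi(s,w,\pi)$ is holomorphic and invertible at $s=0$.
\item For every bad block $u$, the operator $N_\psi(s,u,\pi)$ is holomorphic at $s=\frac12$ and has at most a simple pole at $s=-\frac12$.
\end{enumerate}
Moreover, $\Pi_\psi$ is multiplicity-free.
\end{thm}

Since $\pi$ is not assumed to be unitary, conditions (1) and (2) also imply unitarity. For $p$-adic $F$, multiplicity one is a theorem of M{\oe}glin (\cite{Moe11}). She also proved that $N_\psi(s,\delta,\pi)$ is holomorphic for $s\geq0$ when $\pi\in\Pi_\psi$ and $\delta$ is a discrete series (\cite{Moe10}). Theorem \ref{thm main} is a converse to results of this kind. It may also be viewed as a non-tempered version of the description of discrete series parameters by reducibility (\cite{MT02}).

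To describe $\Psi(\pi)$, we single out a two-dimensional symplectic representation $\varrho$ of $L_F$. It is the standard representation of $\mathrm{SU}(2)$ if $F$ is $p$-adic, and $\varrho=\mathrm{Ind}_{\BC^\times}^{W_\R}(z/|z|)$ if $F=\R$. For a bad block $u$, set
\[
\partial u=u\otimes S_2-u\otimes\varrho,
\]
a virtual sum of good blocks. Recall that $\psi$ determines an $L$-parameter $\phi_\psi$, obtained by replacing $S_b$ with $|\cdot|^{(b-1)/2}+\dots+|\cdot|^{-(b-1)/2}$. We extend this map linearly and use it to identify a virtual sum of blocks with its image. The $L$-parameter $\phi_\pi$ of $\pi$ is of \emph{good parity} if it is a virtual sum of good blocks. Finally, let $p_u^{\pm}(\pi)\geq 0$ be the order of the pole of $N_{\phi_\pi}(s,u,\pi)$ at $s=\pm\frac12$.

\begin{thm}\label{thm intersection}
Let $\pi$ be an irreducible unitary representation of $G$ such that $\phi_\pi$ is of good parity. Then $\Psi(\pi)$ consists exactly of the local Arthur parameters of the form
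\[
\psi=\phi_\pi+\sum_{u\ \mathrm{bad}}c_u\,\partial u,\qquad c_u\in\Z,\quad p_u^+(\pi)\leq c_u\leq 1-p_u^-(\pi).
\]
\end{thm}

\begin{thm}\label{thm max}
If in addition $\pi$ is of Arthur type, then
\[
\psi^{max}(\pi):=\phi_\pi+\sum_{u\ \mathrm{bad}}p_u^+(\pi)\,\partial u
\]
has no negative multiplicities and belongs to $\Psi(\pi)$. Thus $\Psi(\pi)$ consists of the local Arthur parameters $\psi^{max}(\pi)+\sum_{u\in S}\partial u$, where $S$ is a finite set of bad blocks with $p^+_u(\pi)=p^-_u(\pi)=0$.
\end{thm}

Adding $\partial u$ makes a parameter less tempered, so $\psi^{max}(\pi)$ is the unique most tempered member of $\Psi(\pi)$. For $p$-adic $F$, each raising operator of \cite{HLL22} subtracts a nonempty sum of terms $\partial u$. Hence Theorem \ref{thm max} gives a closed formula for the parameter $\psi^{max}(\pi)$ of \cite{HLL22,Haz24}. For $F=\R$, it shows that such a parameter exists.

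The proof starts from the fact that $u|\cdot|^{1/2}\times u|\cdot|^{-1/2}$ has two constituents, with parameters $u\otimes S_2$ and $u\otimes\varrho$. Through endoscopy, this relates the packets of $\psi$, $\psi+u\otimes S_2$ and $\psi+u\otimes\varrho$. We show that the same relation describes the two Jantzen layers of $u|\cdot|^{1/2}\rtimes\pi$, and we induct from the tempered case. To control the layers, we first induce from many good blocks, which makes them irreducible. We then remove these blocks by a cancellation theorem (Corollary \ref{cor cancellation}). The arguments in \S\ref{sec discrete} adapt the $R$-matrix method of Kang, Kashiwara, Kim and Oh (\cite{KKKO15}), which Lapid and M\'inguez carried over to $p$-adic general linear groups (\cite{LM18}). For $p$-adic $F$ and $\pi$ of Arthur type, the socles of these induced representations were computed by Atobe (\cite{Ato22}).

Several related problems are not treated here. We do not give a combinatorial rule for the numbers $p_u^\pm(\pi)$, and we do not consider even orthogonal groups, unitary groups or inner forms. We also take Arthur's local theorems as given; see \cite{AGIKMS24} for their dependence on the twisted weighted fundamental lemma.

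The article is organized as follows. In \S\ref{sec setup}, we fix notation and state the results that we use. In \S\ref{sec levels}, we study intertwining operators at $s=0,\pm\frac12$ and prove the cancellation theorem. In \S\ref{sec proof}, we prove Theorems \ref{thm main} and \ref{thm intersection}. In \S\ref{sec max}, we prove Theorem \ref{thm max} and give two examples.

\section{Setup}\label{sec setup}

The type of $G_n$ is fixed throughout, but $n$ varies. We write $\nu=|\det|$, and we use $\times$ and $\rtimes$ for normalized parabolic induction.

\subsection{Representations}
All representations have finite length. If $F=\R$, they are Casselman--Wallach representations, subrepresentations are closed, and tensor products are completed. The head of a representation is its maximal semisimple quotient. We write $[V]$ for the class of $V$ in the Grothendieck group.

\begin{lemma}\label{lem sandwich}
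Let $\tau_1,\tau_2$ be irreducible representations of general linear groups, and let $\sigma\subseteq\tau_1\times\tau_2$ and $Z\subseteq\tau_2\rtimes V$ be subrepresentations.
\begin{enumerate}
\item If $\sigma\neq0$ and $\sigma\rtimes V\subseteq\tau_1\rtimes Z$, then $Z=\tau_2\rtimes V$.
\item If $\sigma\neq\tau_1\times\tau_2$ and $\tau_1\rtimes Z\subseteq\sigma\rtimes V$, then $Z=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), evaluation at the identity maps $\sigma$ to a nonzero, hence dense, invariant subspace of $\tau_1\otimes\tau_2$. It therefore maps $\sigma\rtimes V$ to a dense subspace of $\tau_1\otimes(\tau_2\rtimes V)$, and by assumption this subspace lies in $\tau_1\otimes Z$. Part (2) follows by taking annihilators in the contragredient.
\end{proof}

\subsection{Blocks}
The \emph{height} of a block $u=\delta\otimes S_b$ is $b$. As a representation, $u$ is the Langlands quotient of $\delta\nu^{(b-1)/2}\times\dots\times\delta\nu^{-(b-1)/2}$. A sum of blocks is identified with the product of the corresponding representations. We put
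\[
u^\pm=u\nu^{\pm1/2},\qquad u\up=\delta\otimes S_{b+1},\qquad u\dn=\delta\otimes S_{b-1},
\]
\[
u^A=u\otimes S_2=u\up+u\dn,\qquad u^D=u\otimes\varrho,
\]
where $u\dn$ is omitted if $b=1$. Thus $\partial u=u^A-u^D$. There are maps
\begin{equation}\label{eqn speh}
\delta\nu^{b/2}\times u\dn\twoheadrightarrow u^+,\qquad u^-\hookrightarrow\delta\nu^{-b/2}\times u\dn.
\end{equation}

If $F=\R$, the self-dual irreducible representations of $L_F$ are $1$, $\sgn$ and $\delta_t=\mathrm{Ind}_{\BC^\times}^{W_\R}(z/|z|)^t$ for $t\geq1$. We have $\sgn\otimes\varrho=\varrho=\delta_1$ and $\delta_t\otimes\varrho=\delta_{t+1}+\delta_{t-1}$, where $\delta_0=1+\sgn$. For every $F$, the sum $u^A+u^D$ is multiplicity-free and its blocks have type opposite to that of $u$. We call them the \emph{neighbors} of $u$. This relation is symmetric, so it makes the set of blocks a graph.

\begin{thm}\label{thm GL}
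Let $u,u_1,\dots,u_k$ be blocks.
\begin{enumerate}
\item \textup{(\cite{Tad86,Vog86})} If $a_i\in\R$ and $|a_i-a_j|<1$ for all $i,j$, then $u_1\nu^{a_1}\times\dots\times u_k\nu^{a_k}$ is irreducible.
\item \textup{(\cite{Tad87,BR10})} We have $[u^+\times u^-]=[u^A]+[u^D]$.
\end{enumerate}
\end{thm}

Every $L$-parameter of good parity can be written as
\begin{equation}\label{eqn L-param}
\phi=\phi_0+\sum_i\big(u_i^A-2u_i\dn\big),
\end{equation}
where $\phi_0$ is tempered and the $u_i$ are bad. The term with $u_i=\delta\otimes S_b$ is $\delta\nu^{b/2}+\delta\nu^{-b/2}$. By looking at the blocks of greatest height, we see that the $\partial u$ are linearly independent, and we obtain the following.

\begin{lemma}\label{lem height}
Let $\phi$ be as in \eqref{eqn L-param} and let $\psi=\phi+\sum c_v\partial v$ with all $c_v\geq0$. Suppose that the blocks of $\psi$ have height at most $h$, where $h\geq 1$. Then every $u_i$, and every $v$ with $c_v>0$, has height less than $h$. If $v$ has height $h-1$, then $v\up$ has multiplicity $c_v+\#\{i \ | \ u_i=v\}$ in $\psi$.
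\end{lemma}

\subsection{Intertwining operators}\label{sec operators}
Fix an additive character of $F$. For a virtual representation $\rho$ of $L_F$, set
\[
r(s,\rho)=\frac{L(s,\rho)}{\epsilon(s,\rho)L(s+1,\rho)}.
\]
A \emph{unit} is a meromorphic function with no zeros or poles on the real axis.

\begin{lemma}\label{lem factors}
Let $\rho$ be a self-dual virtual representation of $L_F\times\SL_2(\BC)$, bounded on $L_F$, and let $m_c$ be the multiplicity of $1\otimes S_c$ in $\rho$. Then $f(s)=r(s,\rho\otimes(S_2-\varrho))$ satisfies $f(s)f(-s)=1$, and up to a unit
\[
f(s)=\prod_{c\geq1}\Big(\frac{s+c/2}{s-c/2}\Big)^{m_c}.
\]
\end{lemma}

\begin{proof}
Let $\delta$ be a bounded irreducible representation of $L_F$. The explicit formulas for local factors show that $\delta\otimes S_2$ and $\delta\otimes\varrho$ have the same $\gamma$-factor, which gives the first claim. They also show that the quotient of their $L$-factors is $(s-\frac12)^{-1}$ times a unit if $\delta=1$, and is a unit otherwise. The product over the weights of $S_c$ then telescopes.
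\end{proof}

Let $\mathbf r=\wedge^2$ if $G$ is symplectic and $\mathbf r=\Sym^2$ otherwise. For any block $u$, we have
\begin{equation}\label{eqn plethysm}
\mathbf r(u^A)-\mathbf r(u^D)=\mathbf r(u)\otimes(S_2+\varrho)\otimes(S_2-\varrho).
\end{equation}
Let $\tau,\sigma$ be products of irreducible representations of general linear groups. Inside local factors, they stand for the sums of the parameters of their factors. Let $\tau^\theta$ be the twist of $\tau$ by inverse transpose, and fix an isomorphism $u^\theta\cong u$ for each block $u$. Writing $M$ for the standard intertwining operators, we define
\begin{align*}
R(\tau\nu^s,\sigma)&=\frac{M(\tau\nu^s,\sigma)}{r(s,\tau\otimes\sigma^\vee)}:\ \tau\nu^s\times\sigma\rightarrow\sigma\times\tau\nu^s,\\
N_\psi(s,\tau,V)&=\frac{M(s,\tau,V)}{r(s,\tau\otimes\psi)\,r(2s,\mathbf r(\tau))}:\ \tau\nu^s\rtimes V\rightarrow\tau^\theta\nu^{-s}\rtimes V.
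\end{align*}
Here $\psi$ may be virtual, or may be an $L$-parameter. Laurent expansions are taken in the compact picture, and an induced operator is denoted by the same symbol as the original. The operator $M(s,\tau,V)$ is functorial in $\tau$ and $V$. We have the usual factorizations
\begin{align}
N_{\psi+\sigma+\sigma^\vee}(s,\tau,\sigma\rtimes V)&=R(\sigma,\tau^\theta\nu^{-s})\circ N_\psi(s,\tau,V)\circ R(\tau\nu^s,\sigma),\label{eqn factor1}\\
N_\psi(s,\sigma\times\tau,V)&=N_\psi(s,\sigma,V)\circ R(\sigma\nu^s,\tau^\theta\nu^{-s})\circ N_\psi(s,\tau,V).\label{eqn factor2}
\end{align}
Identities of this kind are understood up to nonzero constants. These depend on measures and Weyl group representatives, but not on $V$.

Let $\pi$ be irreducible. Merge the Langlands data of $\pi$ and of the factors of $\tau$, replace each $\delta\nu^x$ with $x<0$ by its dual, and arrange the exponents in decreasing order. Let $I$ be the representation induced from the result. We call the summands of the head of $I$ the \emph{Langlands constituents} of $\tau\rtimes\pi$. Their $L$-parameter is $\tau+\phi_\pi+\tau^\vee$. The next lemma is well known (compare \cite{Zha97}).

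\begin{lemma}\label{lem Langlands}
Let $\pi$ be irreducible and put $N=N_{\phi_\pi}$.
\begin{enumerate}
\item We have $N(-s,\tau^\theta,\pi)N(s,\tau,\pi)=1$. If $\tau$ and $\pi$ are unitary, then $N(s,\tau,\pi)$ is holomorphic and invertible at $s=0$.
\item The operator $N(s,\tau,\pi)$ has no zeros. The same holds for $R$.
\item The Langlands constituents are subquotients of $\tau\rtimes\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity in (1) is \cite[Proposition 2.3.1]{Art13} for tempered data, and it extends by \eqref{eqn factor1} and \eqref{eqn factor2}. For unitary data it shows that $N$ is unitary on the imaginary axis. For (2) and (3), we may work at $s=0$. The normalized long intertwining operator on $I$ is holomorphic there, and its image is the head of $I$. It factors as $B\circ N(s,\tau,\pi)\circ A$. Here $A$ and $B$ are holomorphic, because they are composed of normalized rank one operators with tempered data and nonnegative exponent. Both claims follow, and the argument for $R$ is the same.
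\end{proof}

\begin{lemma}\label{lem R}
Let $u,v$ be blocks and let $a,b\in\{0,\pm\frac12\}$.
\begin{enumerate}
\item Unless $u=v$ and $|a-b|=1$, the operator $R(v\nu^{a+z},u\nu^b)$ is holomorphic and invertible at $z=0$. If $u=v$ and $a=b$, its value is a scalar, which we normalize to be $1$.
\item The operator $R(u^+\nu^z,u^-)$ is holomorphic at $z=0$, with kernel $u^D$ and image $u^A$. Its inverse has a simple pole, whose residue has image $u^D$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|a-b|<1$, the induced representation is irreducible, and neither $R$ nor its inverse vanishes. This proves (1) in that case. Now consider $R(v^+\nu^z,u^+\times u^-)$. It respects a filtration whose two graded pieces are the non-isomorphic irreducible representations $v^+\times u^A$ and $v^+\times u^D$. It is invertible on the first. By Lemma \ref{lem factors}, on the second it is invertible if $u\neq v$ and has a simple zero if $u=v$. It has no pole, since the leading coefficient would be a nonzero map between the two pieces. As it is the composite of the invertible operator $R(v^+\nu^z,u^+)$ with $R(v^+\nu^z,u^-)$, the remaining claims follow.
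\end{proof}

We write $0\rightarrow u^D\xrightarrow{\ i\ }u^+\times u^-\xrightarrow{\ p\ }u^A\rightarrow0$ for the resulting exact sequence.

\subsection{Local Arthur packets}
Let $\psi$ be of good parity. Each member $\pi$ of the multi-set $\Pi_\psi$ carries a character $\epsilon_\pi$ of the component group of $\psi$. For a block $w\subseteq\psi$, let $\epsilon_\pi(w)$ be its value on the element which is $-1$ on one copy of $w$ and $1$ on the other summands. If $G$ is symplectic, we multiply this element by its determinant. Let $s_\psi=\psi(1,-1)$, and let $\pi_\psi$ be the product of the blocks of $\psi$.

\begin{thm}[{\cite[Theorems 1.5.1, 2.2.1, 2.4.1, Propositions 2.4.3, 7.4.1]{Art13}}]\label{thm Arthur}
The following hold.
\begin{enumerate}
\item The packet $\Pi_\psi$ consists of unitary representations and contains the nonempty $L$-packet $\Pi_{\phi_\psi}$. If $\psi$ is tempered, the two are equal and multiplicity-free.
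\item Let $w$ be a good block. Then $\Pi_{\psi+2w}$ is the multi-set of irreducible summands $\Sigma$ of the eigenspaces of $N_\psi(0,w,\pi)$ on $w\rtimes\pi$, for $\pi\in\Pi_\psi$. We have $\epsilon_\Sigma(w')=\epsilon_\pi(w')$ for $w'\subseteq\psi$. The eigenvalue on $\Sigma$ is $c\,\epsilon_\Sigma(w)$, where $c\neq0$ depends only on $\psi$ and $w$.
\item For each parameter $\psi'$ of a quasi-split symplectic or special orthogonal group, there is a stable distribution $S_{\psi'}$ whose twisted transfer is the twisted character of $\pi_{\psi'}$, and twisted transfer is injective. If $s$ centralizes $\psi$, $s^2=1$, and the eigenspaces $\psi_1,\psi_2$ of $s$ have trivial determinant, then the endoscopic transfer of $S_{\psi_1}\otimes S_{\psi_2}$ is $\sum_{\pi\in\Pi_\psi}\epsilon_\pi(s_\psi s)[\pi]$.
\end{enumerate}
\end{thm}

Part (2) is the local intertwining relation, rewritten using linear independence of characters. In (3), distributions on even special orthogonal groups are restricted to functions invariant under the outer automorphism.

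\subsection{Reduction to good parity}\label{sec reduction}
A general parameter has the form $\psi=\tau+\psi_{gp}+\tau^\vee$, where $\psi_{gp}$ is the sum of its good blocks. Then $\Pi_\psi$ consists of the representations $\pi=\tau\rtimes\pi_{gp}$ with $\pi_{gp}\in\Pi_{\psi_{gp}}$, and these are irreducible (\cite[Theorem 6]{Moe06}, \cite[Th\'eor\`eme 5.4]{MR19}). By Theorem \ref{thm main} and Lemma \ref{lem adapted} below, $\phi_{\pi_{gp}}$ is of good parity. Since $\pi$ is its own Langlands constituent, it determines $\tau+\tau^\vee$ and $\pi_{gp}$. Hence
\[
\Psi(\pi)=\{\tau+\psi'+\tau^\vee \ | \ \psi'\in\Psi(\pi_{gp})\},
\]
and every member of $\Psi(\pi_{gp})$ is of good parity. From now on, all parameters are of good parity.

\section{Levels and cancellation}\label{sec levels}

Unless stated otherwise, $w,x$ denote good blocks and $u,v$ denote bad blocks. A \emph{virtual parameter} is an integral combination of good blocks with the same dimension as a parameter.

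\subsection{Levels}
We say that an irreducible representation $\pi$ is \emph{adapted} to a virtual parameter $\psi$ if it satisfies condition (1) of Theorem \ref{thm main}. We let $\HH(\psi)$ be the set of irreducible representations satisfying both conditions of that theorem.

\begin{lemma}\label{lem adapted}
Suppose that $\pi$ is adapted to some virtual parameter. Then $\phi_\pi$ is of good parity, and $\pi$ is adapted to $\psi$ if and only if $\psi=\phi_\pi+\sum c_u\partial u$ for some integers $c_u$. In this case $N_\psi(-s,\tau,\pi)N_\psi(s,\tau,\pi)=1$ for every block $\tau$.
\end{lemma}

\begin{proof}
Let $\pi$ be adapted to $\psi$, and let $\delta$ be a good block of height one. By Lemma \ref{lem Langlands}(1), $r(s,\delta\otimes\psi)$ and $r(s,\delta\otimes\phi_\pi)$ have the same order at $s=0$. Let $\psi^\Delta$ be obtained from $\psi$ by replacing each $S_b$ with $\Sym^{b-1}\varrho$. Then $\psi-\psi^\Delta$ is a combination of the $\partial u$. By Lemma \ref{lem factors}, the order of the pole of $r(s,\delta\otimes\psi)$ at $0$ is the multiplicity of $\delta$ in $\psi^\Delta$.

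A summand of $\phi_\pi$ can affect the order of $r(s,\delta\otimes\phi_\pi)$ at $0$ only if it has the form $\delta'\nu^y$, with $2y\in\Z$ and $\delta'\otimes S_{2|y|+1}$ good. If $\phi'$ is the sum of these summands, we conclude that $(\phi')^\Delta=\psi^\Delta$. Comparing dimensions gives $\phi'=\phi_\pi$, so $\psi$ has the stated form. The other assertions follow from Lemmas \ref{lem factors} and \ref{lem Langlands}(1).
\end{proof}

Below, $V$ is a nonzero subquotient of $\tau\rtimes\pi$, where $\pi$ is adapted to a virtual parameter and $\tau$ is a product of representations $w$ and $v^\pm$. We adopt the following convention, which agrees with \eqref{eqn factor1}: \emph{unless another parameter is named, each factor $w$ adds $2w$ to the parameter, each factor $v^\pm$ adds $v^A$, and subquotients keep the same parameter.}

By \eqref{eqn factor1} and Lemma \ref{lem R}, the operator $K(w,V):=N_\psi(0,w,V)$ is an automorphism of $w\rtimes V$ whose square is a scalar. We say that $V$ is \emph{$w$-scalar} if $K(w,V)$ is itself a scalar.

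\begin{defn}
Let $N(z)=N_\psi(\frac12+z,u,V)$. Let $e_u^-(V)$ be the order of vanishing of $N(z)$ at $z=0$, and let $e_u^+(V)$ be the order of the pole of $N(z)^{-1}$. Either may be negative. The \emph{levels} of $V$ at $u$ are the integers in the interval $I_u(V)=[e_u^-(V),e_u^+(V)]$.
\end{defn}

Thus an adapted $\pi$ lies in $\HH(\psi)$ if and only if $I_u(\pi)\subseteq[0,1]$ for all $u$. The family $N(z)$ defines the Jantzen filtration of $u^+\rtimes V$, whose layers $\mathrm{gr}^j$ vanish unless $j\in I_u(V)$. The \emph{top layer} $\mathrm{gr}^{e^-}$ is the image of the leading coefficient of $N(z)$. It is a quotient of $u^+\rtimes V$ and a subrepresentation of $u^-\rtimes V$. The \emph{bottom layer} $\mathrm{gr}^{e^+}$ is the image of the leading coefficient of $N(z)^{-1}$. It is a subrepresentation of $u^+\rtimes V$ and a quotient of $u^-\rtimes V$. We write $J_u(V)=\sum_j j[\mathrm{gr}^j]$. After poles are cleared, such a sum is the class of the cokernel of the family over $\BC[[z]]$. Hence it is additive in exact sequences and under composition of families.

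\begin{lemma}\label{lem formal}
The following hold.
\begin{enumerate}
\item Replacing $\psi$ by $\psi+\sum c_v\partial v$ translates $I_u(V)$ by $c_u$. If $\pi$ is irreducible and $\psi=\phi_\pi+\sum c_v\partial v$, then $c_u\in I_u(\pi)$.
\item If $V'$ is a subquotient of $V$, then $I_u(V')\subseteq I_u(V)$. For a direct sum, $I_u$ is the smallest interval containing the intervals of the summands.
\item If $\sigma$ is a good block, or $\sigma=v^\pm$ with $v\neq u$, then $I_u(\sigma\rtimes V)=I_u(V)$.
\item If $V$ is $w$-scalar and $\sigma$ is a good block or $v^\pm$, then every subquotient of $\sigma\rtimes V$ is $w$-scalar. For any $V$, each eigenspace of $K(w,V)$ is $w$-scalar, and opposite eigenspaces have opposite scalars.
\item We have $I_u(u^+\rtimes V)=[e_u^-(V),e_u^+(V)+1]$ and
\[
J_u(u^+\rtimes V)=u^+\rtimes J_u(V)+[u^D\rtimes V].
\]
If $0\neq V'\subseteq u^+\rtimes V$ maps to zero in the top layer, then $e_u^-(V')>e_u^-(V)$.
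\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{lem factors}, and from Lemma \ref{lem Langlands}(2) applied at $s=\pm\frac12$. Part (2) is functoriality. Parts (3) and (4) follow from \eqref{eqn factor1} and Lemma \ref{lem R}(1). In particular, $K(w,w\rtimes V)$ is a constant multiple of the operator induced from $K(w,V)$.

For (5), the operator attached to $u^+\rtimes V$ is
\[
R(u^+,u^-\nu^{-z})\circ N(z)\circ R(u^+\nu^z,u^+).
\]
This and Lemma \ref{lem R} give the formula for $J_u$. Let $N_0$ and $N_1$ be the leading coefficients of $N(z)$ and $N(z)^{-1}$. The coefficient of $z^{e^-}$ in the composite is $p\circ N_0$. It is nonzero by Lemma \ref{lem sandwich}(2), and it kills $u^+\rtimes V'$. The coefficient of $z^{-e^+-1}$ in the inverse has the same image as $N_1\circ i$, which is nonzero by Lemma \ref{lem sandwich}(1).
\end{proof}

The next lemma relates the operators at $s=\frac12$ to those at $s=0$.

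\begin{lemma}\label{lem signs}
There are constants $c_A,c_D\neq0$, depending only on $u$ and $\psi$, with the following properties.
\begin{enumerate}
\item If $V$ is $w$-scalar for all $w\subseteq u^A$, then $\prod_{w\subseteq u^A}K(w,V)=c_A(-1)^{e_u^-(V)}$. In particular, $e_u^-$ then has the same parity for all nonzero subquotients of $V$.
\item If $V$ is $w$-scalar for all $w\subseteq u^D$, then $\prod_{w\subseteq u^D}K(w,V)=c_D(-1)^{e_u^+(V)}$.
\item Suppose that $e_u^+(V)-e_u^-(V)\leq1$ and that $V$ is $u\dn$-scalar (no condition if $u$ has height one). Then there are decompositions
\[
u^+\times u^-\rtimes V\cong\bigoplus_j u^+\rtimes\mathrm{gr}^j,\qquad u^-\times u^+\rtimes V\cong\bigoplus_j u^-\rtimes\mathrm{gr}^j
\]
such that, for each nonzero eigenspace $\Sigma$ of $K(u\up,V)$, the representation $u\dn\rtimes\Sigma\subseteq u^A\rtimes V$ is the image under $p$ of one summand on the left and embeds in one summand on the right.
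\end{enumerate}
\end{lemma}

\begin{proof}
On $u^+\times u^-\rtimes V$, consider
\[
\KK(z)=N(z)\circ R(2z)\circ N(-z)^{-1},\qquad R(2z)=R(u^+\nu^z,u^+\nu^{-z}).
\]
By \eqref{eqn factor2} and Lemma \ref{lem adapted}, this is $N_\psi(z,u^+\times u^-,V)$. So it preserves $u^D\rtimes V$. By Lemma \ref{lem factors} and \eqref{eqn plethysm}, it induces $N_\psi(z,u^A,V)$ and $N_\psi(z,u^D,V)$ on the two graded pieces, up to functions which are independent of $V$ and are holomorphic and nonzero at $0$. Let $\KK_A$ and $\KK_D$ be the values of the induced operators at $0$. By \eqref{eqn factor2}, under the hypotheses of (1) and (2) they are constant multiples of the stated products. Under the hypothesis of (3), $\KK_A$ is a multiple of the operator induced from $K(u\up,V)$.

Recall that $R(0)=1$, and compare leading coefficients in
\[
p\,\KK(z)N(-z)=p\,N(z)R(2z),\qquad N(z)^{-1}\KK(z)\,i=R(2z)N(-z)^{-1}i.
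\]
With $N_0,N_1$ as in the previous proof, we get
\[
\KK_A\,pN_0=(-1)^{e^-}pN_0,\qquad N_1i\,\KK_D=(-1)^{e^+}N_1i.
\]
Since $pN_0$ and $N_1i$ are nonzero, (1) and (2) follow.

For (3), we may assume that $e^-=0$. Then
\[
\KK(z)-1=\big(N(z)R(2z)-N(-z)\big)N(-z)^{-1}
\]
is holomorphic at $0$. We have $\KK(0)N_0=N_0$, and $N_1\KK(0)=-N_1$ if $e^+=1$. So $\KK(0)$ acts by $1$ on the subrepresentation $u^+\rtimes\mathrm{gr}^0$ and by $-1$ on the quotient $u^+\rtimes\mathrm{gr}^1$. Its eigenspaces give the first decomposition, and $p$ maps them onto the eigenspaces of $\KK_A$. The second decomposition comes in the same way from $N_\psi(z,u^-\times u^+,V)$, whose restriction to $u^A\rtimes V$ at $z=0$ is a nonzero multiple of $\KK_A$.
\end{proof}

\subsection{Induction from discrete series}\label{sec discrete}
We call a subrepresentation $X\subseteq\tau\rtimes\sigma$ \emph{full} if it is not contained in $\tau\rtimes\sigma'$ for any proper subrepresentation $\sigma'$ of $\sigma$. If $\sigma$ is irreducible, then every nonzero $X$ is full.

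Let $\tau_1,\tau_2$ be irreducible representations of $\GL_d(F)$, and let $X\subseteq\tau_2\rtimes\sigma$ be full. Elements of $\tau_1\rtimes X$ are sections over the variety of isotropic $d$-planes. Let $\ell_0$ be the base point and let $O=\{\ell \ | \ \ell\cap\ell_0=0\}$. If $f\in\tau_1\rtimes X$ has compact support in $O$, then $f(1)=0$, and
\[
\Phi(f):=(M(\tau_1,\tau_2)f)(1)\in\tau_2\otimes(\tau_1\rtimes\sigma)
\]
is the integral of a compactly supported function. It is therefore defined even at a pole of $M$.

\begin{lemma}\label{lem open cell}
If $Z\subseteq\tau_1\rtimes\sigma$ is a subrepresentation and $\Phi(f)\in\tau_2\otimes Z$ for all such $f$, then $Z=\tau_1\rtimes\sigma$.
\end{lemma}

\begin{proof}
Let $G'$ be the group acting on $X$. Up to the order of the tensor factors,
\[
\Phi(f)(g)=\int_U f(\omega yg)(1)\,dy\qquad(g\in G'),
\]
where $U\cong M_d(F)$ is the unipotent radical in $\GL_{2d}(F)$ and $\omega$ interchanges the two factors $\GL_d(F)$. Let $\overline{N}\subseteq G'$ be the unipotent radical opposite to the inducing parabolic subgroup. The map $(y,\overline n)\mapsto\omega y\overline n$ identifies $U\times\overline N$ with an open subset of $\{\ell\in O \ | \ \ell\perp\ell_0\}$, and the latter set is closed in $O$. So, for any $a\in\tau_1$, $\xi\in X$, $\varphi_1\in C_c^\infty(U)$ and $\varphi\in C_c^\infty(\overline N)$, there is an $f$ whose restriction to this closed set is $\varphi_1(y)\varphi(\overline n)\,a\otimes\xi$, extended by zero. If $\int\varphi_1=1$, then $\Phi(f)$ is the section $\varphi(\overline n)\,a\otimes\xi(1)$, supported in the big cell. Since $X$ is full, the vectors $\xi(1)$ are dense in $\tau_2\otimes\sigma$. Hence $Z$ contains all sections supported in the big cell, and these generate $\tau_1\rtimes\sigma$.
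\end{proof}

\begin{lemma}\label{lem positive}
Let $\delta$ be any block of height one, let $t>0$, and put $\eta=\delta\nu^t$. Let $Y,Y'$ be irreducible.
\begin{enumerate}
\item The head of $\eta\rtimes Y$ is irreducible, and it determines $Y$.
\item A nonzero quotient of $\eta\rtimes Y$ which embeds in $\eta^\vee\rtimes Y'$ is irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X\subseteq\eta^\vee\rtimes\sigma$ be full, and let $T:\eta\rtimes\sigma\rightarrow\eta^\vee\rtimes\sigma$ be the leading coefficient of $M(z,\eta,\sigma)$ at $0$. By functoriality, $M(z,\eta,\eta^\vee\rtimes\sigma)$ maps $\eta\nu^z\rtimes X$ into $\eta^\vee\nu^{-z}\rtimes X$. Factor it as in \eqref{eqn factor1}. The factor $M(\eta\nu^z,\eta^\vee)$ converges at $z=0$. The factor $M(\eta^\vee,\eta^\vee\nu^{-z})$ has scalar leading coefficient. Therefore
\[
T\circ M(\eta,\eta^\vee)\,(\eta\rtimes X)\subseteq\eta^\vee\rtimes X.
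\]
Lemma \ref{lem open cell} with $Z=T^{-1}(X)$ shows that $X\supseteq\mathrm{Im}\,T$. The same lemma with $Z=\ker T$ shows that the left side is nonzero.

For irreducible $\sigma$, it follows that $\mathrm{Im}\,T$ is the unique irreducible subrepresentation of $\eta^\vee\rtimes\sigma$. Suppose that an irreducible $X$ embeds in both $\eta^\vee\rtimes\sigma_1$ and $\eta^\vee\rtimes\sigma_2$, with $\sigma_1\not\cong\sigma_2$ irreducible. Its diagonal embedding is full for $\sigma=\sigma_1\oplus\sigma_2$. But $T$ respects the two summands, so $X\supseteq\mathrm{Im}\,T$ meets one of them, a contradiction. Taking contragredients gives (1).

Now let $X$ be as in (2) and take $\sigma=Y'$. We have seen that $M(z,\eta,X)$ has the same order at $0$ for every nonzero $X\subseteq\eta^\vee\rtimes Y'$, and that its leading coefficient has image in $\eta^\vee\rtimes\mathrm{Im}\,T$. Hence the order is strictly greater for $X/\mathrm{Im}\,T$, if this quotient is nonzero. By duality, the order is the same for all nonzero quotients of $\eta\rtimes Y$. Thus $X=\mathrm{Im}\,T$.
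\end{proof}

\begin{lemma}\label{lem zero}
Let $\delta$ be a good block of height one and let $\pi$ be irreducible and adapted. Then each nonzero eigenspace of $K(\delta,\pi)$ is irreducible, and it determines $\pi$ among adapted representations.
\end{lemma}

\begin{proof}
Let $\sigma$ be $\pi$ or $\pi\oplus\pi'$, where $\pi'\not\cong\pi$ is adapted to the same parameter. Put $K(z)=N_\psi(z,\delta,\sigma)$ and $K=K(0)$, and let $X\subseteq\delta\rtimes\sigma$ be irreducible and full. Write $R(z)=R(\delta\nu^z,\delta)$. Since $L(z,\delta\otimes\delta)$ has a simple pole at $0$, we have $R(z)=z\,c(z)M(\delta\nu^z,\delta)$ with $c=c(0)\neq0$. Also $R(0)=1$ and $R(z)^{-1}=R(-z)$.

By \eqref{eqn factor1}, $R(z)K(z)R(z)$ maps $\delta\nu^z\rtimes X$ into $\delta\nu^{-z}\rtimes X$. At $z=0$, this shows that $K$ preserves $X$, so it acts there by a scalar $\kappa\neq0$. For $f$ as in Lemma \ref{lem open cell}, we may thus write
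\[
K(z)R(z)f=R(-z)\big(\kappa f+zg+O(z^2)\big),\qquad g\in\delta\rtimes X.
\]
Evaluate at the identity and use $f(1)=0$. The coefficients of $z$ give
\[
cK\Phi(f)=-c\kappa\Phi(f)+g(1).
\]
Hence $(K+\kappa)\Phi(f)\in\delta\otimes X$. By Lemma \ref{lem open cell}, $X$ contains the image of $K+\kappa$, so $X$ is the whole $\kappa$-eigenspace of $K$.

For $\sigma=\pi$, this is the first claim. If $\delta\rtimes\pi$ and $\delta\rtimes\pi'$ have a common summand, then Lemma \ref{lem adapted} shows that $\pi$ and $\pi'$ are adapted to the same parameters. A diagonal copy of the summand is then full but is not an eigenspace, which is a contradiction.
\end{proof}

\subsection{Saturated representations}
For a bad block $u$, let $\Omega(u)$ be the smallest set which contains the blocks of $u\dn+u^D$ and which contains $\Omega(w\dn)$ for each of its members $w$ of height at least two. It is a finite set of good blocks, none higher than $u$. A set of good blocks is \emph{closed} if it contains $\Omega(w\dn)$ for each of its members $w$ of height at least two. We say that $V$ is \emph{$u$-saturated} if it is $w$-scalar for all $w\in\Omega(u)$.

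Let $\CC_b$ be the class of irreducible adapted representations with $e_v^+-e_v^-\leq1$ for all $v$ of height less than $b$. Put $\CC=\bigcap_b\CC_b$, so that $\HH(\psi)\subseteq\CC$. In the next proposition, ``determines $X$'' means determines it among the representations satisfying the same hypotheses.

\begin{prop}\label{prop saturated}
Let $w$ be good and let $u$ be bad, both of height $b$.
\begin{enumerate}
\item Let $X\in\CC_b$, and assume that $X$ is $w\dn$-saturated if $b\geq2$. Then each nonzero eigenspace of $K(w,X)$ is irreducible and determines $X$.
\item Let $X\in\CC_b$ be $u$-saturated. The top layer $Y_0$ and the bottom layer $Y_1$ of $u^+\rtimes X$ are irreducible. They are its head and its socle, and each determines $X$. The representation $u^D\rtimes X$ is irreducible, is the socle of $u^+\rtimes Y_1$, and has multiplicity one in $u^+\times u^+\rtimes X$. In particular, $Y_1$ has multiplicity one in $u^+\rtimes X$.
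\item In the situation of (2), if $I_u(X)=\{e\}$, then $Y_0=Y_1=u^+\rtimes X$ has levels $[e,e+1]$. If $I_u(X)=[e,e+1]$, then
\[
I_u(Y_0)=\{e\},\qquad e+2\in I_u(Y_1)\subseteq[e+1,e+2].
\]
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) for $b=1$ is Lemma \ref{lem zero}. We assume (1) in heights at most $b$, and prove (2) and (3) in height $b$ and (1) in height $b+1$.

Let $X\in\CC_b$ be $u$-saturated. By Lemma \ref{lem formal}, every constituent of $u^+\rtimes X$ has the same two properties. By repeated use of (1), both $u\dn\rtimes X$ and $Z=u^D\rtimes X$ are irreducible, and each determines $X$. The assertions about $Y_0$ now follow from \eqref{eqn speh} and Lemma \ref{lem positive}.

We have $[u^+\times u^\pm\rtimes X]=[u^A\rtimes X]+[Z]$. With respect to $\psi+2u^A$, the levels of $u^A\rtimes X$ are $I_u(X)$, while those of $Z$ are $I_u(X)+2$. So $Z$ is not a subquotient of $u^A\rtimes X$, and it has multiplicity one. By Lemma \ref{lem sandwich}(1), $Z$ embeds in $u^+\rtimes Y$ for each irreducible quotient $Y$ of $u^-\rtimes X$. By Lemma \ref{lem sandwich}(2), $Z$ is a quotient of $u^-\rtimes Y$ for each irreducible subrepresentation $Y$ of $u^+\rtimes X$. Hence all these $Y$ are one and the same constituent, of multiplicity one. It is both the head and the socle of the bottom layer, so it equals that layer. Applying this to $Y_1$ in place of $X$, we see that the socle of $u^+\rtimes Y_1$ is irreducible, hence equal to $Z$. So $Y_1$ determines $X$. This proves (2).

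The first case of (3) follows from Lemma \ref{lem formal}(5). In the second case, $Z$ is not a subquotient of $u^+\rtimes Y_0$, so $p$ embeds $u^+\rtimes Y_0$ in $u^A\rtimes X$. Lemma \ref{lem formal}(5) then gives
\[
[e_u^-(Y_0),e_u^+(Y_0)+1]\subseteq[e,e+1].
\]
The same lemma gives $I_u(Y_1)\subseteq[e+1,e+2]$. Since $Z\subseteq u^+\rtimes Y_1$ has level $e+3$, we get $e_u^+(Y_1)=e+2$.

Finally, let $w=u\up$ and $X\in\CC_{b+1}$, and let $\Sigma$ be a nonzero eigenspace of $K(w,X)$. By Lemma \ref{lem signs}(3), $u\dn\rtimes\Sigma$ is a quotient of $u^+\rtimes Y$ and embeds in $u^-\rtimes Y'$, for some $Y,Y'\in\{Y_0,Y_1\}$. It is irreducible by \eqref{eqn speh} and Lemma \ref{lem positive}(2), and hence so is $\Sigma$. Being the head of $u^+\rtimes Y$, it determines $Y$. The kernel of $p$ is $Z$. So $Y$ is the top layer of $u^+\rtimes X$ if $u^+\rtimes Y$ is irreducible, and is the bottom layer otherwise. In either case $Y$ determines $X$.
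\end{proof}

\begin{cor}[Cancellation]\label{cor cancellation}
Let $\tau$ be a sum of good blocks whose support is closed, and let $\pi,\pi'\in\CC$. Then $\tau\rtimes\pi$ is semisimple, and its summands are $w$-scalar for all $w\subseteq\tau$. If $\tau\rtimes\pi$ and $\tau\rtimes\pi'$ have a common constituent, then $\pi\cong\pi'$.
\end{cor}

\begin{proof}
Induce from the blocks of $\tau$ one at a time, in order of increasing height. By Lemma \ref{lem formal}(3) and (4), Proposition \ref{prop saturated}(1) applies at each step.
\end{proof}

\section{Proof of Theorems \ref{thm main} and \ref{thm intersection}}\label{sec proof}

We must show that the multi-set $\Pi_\psi$ equals the set $\HH(\psi)$. We first treat tempered parameters, then derive a character identity, and finally carry out the induction.

\subsection{The tempered case}

\begin{prop}\label{prop tempered}
If $\phi$ is tempered, then $\Pi_\phi=\HH(\phi)$.
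\end{prop}

\begin{proof}
Let $\pi\in\HH(\phi)$. By Lemmas \ref{lem adapted} and \ref{lem formal}(1), $\phi=\phi_\pi+\sum c_v\partial v$ with $c_v\geq0$. Lemma \ref{lem height} then gives $\phi_\pi=\phi$.

Conversely, let $\pi\in\Pi_\phi$. It is adapted to $\phi$ by Lemma \ref{lem Langlands}(1). For $u=\delta\otimes S_b$, all three factors of $N_\phi(z,\delta\nu^{b/2}\times u\dn,\pi)$ in \eqref{eqn factor2} are holomorphic at $0$. So $e_u^-(\pi)\geq0$ by \eqref{eqn speh}. We prove that $e_u^+(\pi)\leq1$ by induction on $b$.

Let $\tau$ be the sum of the blocks in $\Omega(u)$. It suffices to show that $d=e_u^+(X)$ is at most $1$ for each irreducible summand $X$ of $\tau\rtimes\pi$. Such an $X$ is unitary and $u$-saturated, and $X\in\CC_b$ by induction. Let $Y$ be the bottom layer of $u^+\rtimes X$, and let $\Xi$ be the head of $u^+\rtimes Y$.

We claim that $\Xi$ has multiplicity one in $u^+\times u^+\rtimes X$. If $\Xi=u^D\rtimes X$, this is Proposition \ref{prop saturated}(2). Otherwise we must count its multiplicity in $u^A\rtimes X$. This representation is unitary, so it is a semisimple quotient of $u^+\rtimes(u^-\rtimes X)$. The multiplicity is therefore at most the number of composition factors $Y'$ of $u^-\rtimes X$ such that $u^+\rtimes Y'$ has head $\Xi$. This number is one by Proposition \ref{prop saturated}(2), which proves the claim.

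Now compare the coefficients of $[\Xi]$ in
\[
J_u(u^+\rtimes X)=u^+\rtimes J_u(X)+[u^D\rtimes X].
\]
The left side is the sum of $J_u(Y')$ over the composition factors $Y'$ of $u^+\rtimes X$, so its coefficient is $e_u^-(Y)$. The coefficient on the right is $d$ or $d+1$. Hence $d\leq e_u^-(Y)$. Write $\phi+2\tau+u^A=\phi_Y+\sum c_v\partial v$. By Lemma \ref{lem formal}, $c_v\geq e_v^-(Y)\geq0$ for all $v$. The only block of height greater than $b$ on the left is a single copy of $u\up$. So $c_u\leq1$ by Lemma \ref{lem height}, and therefore $d\leq1$.
\end{proof}

\subsection{A character identity}
Write $[\Pi_\psi]$ for the sum of the members of $\Pi_\psi$. Put $\epsilon_X(u^A)=\prod_{w\subseteq u^A}\epsilon_X(w)$.

\begin{lemma}\label{lem identity}
For every parameter $\psi$ and bad block $u$, there are signs $\alpha,\beta$ such that
\[
u^+\rtimes[\Pi_\psi]=\alpha\sum_{X\in\Pi_{\psi+u^A}}\epsilon_X(u^A)[X]+\beta\,[\Pi_{\psi+u^D}].
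\]
\end{lemma}

\begin{proof}
Let $b$ be the height of $u$. Write $\psi=\psi_1+\psi_2$, where $\psi_1$ is the sum of the blocks whose height is congruent to $b$ modulo $2$. These are the eigenspaces of $s_\psi$, and they have trivial determinant, as do $u^A$ and $u^D$. Twisted transfer commutes with parabolic induction, so $u^+\rtimes S_{\psi_1}$ transfers to the twisted character of $u^+\times\pi_{\psi_1}\times u^-$. By Theorem \ref{thm GL}, the constituents of this representation are $\pi_{\psi_1+u^A}$ and $\pi_{\psi_1+u^D}$, which are self-dual and non-isomorphic. Therefore
\[
u^+\rtimes S_{\psi_1}=\alpha S_{\psi_1+u^A}+\beta S_{\psi_1+u^D}
\]
for some signs $\alpha,\beta$. Tensor with $S_{\psi_2}$ and apply Theorem \ref{thm Arthur}(3), taking $s$ to be $s_\psi$ on $\psi$ and $(-1)^{b-1}$ on the added blocks. For $\psi$ and for $\psi+u^D$, this $s$ is the image of $-1\in\SL_2(\BC)$. For $\psi+u^A$, it differs from that image by $-1$ on $u^A$. The identity follows.
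\end{proof}

Taking $w'=w$ in Theorem \ref{thm Arthur}(2), we see that
\begin{equation}\label{eqn LIR}
K(w,\pi)=c\,\epsilon_\pi(w)\qquad\text{for }\pi\in\Pi_\psi\text{ and }w\subseteq\psi.
\end{equation}
In particular, $\pi$ is $w$-scalar, and $\epsilon_\pi(w)$ depends only on the isomorphism class of $\pi$.

Suppose that $\psi_0$ contains every block of $\Omega(u)$ and that $\Pi_{\psi_0}$ is a multiplicity-free subset of $\HH(\psi_0)$. Its members are $u$-saturated by \eqref{eqn LIR}. For $j=0,1$, let $T_j$ be the collection of nonzero layers $\mathrm{gr}^j(u^+\rtimes\pi)$ with $\pi\in\Pi_{\psi_0}$. Proposition \ref{prop saturated} and Lemma \ref{lem formal} show that $T_0$ and $T_1$ are multiplicity-free sets of irreducible representations, with
\begin{equation}\label{eqn layers}
T_0\subseteq\HH(\psi_0+u^A)\setminus\HH(\psi_0+u^D),\qquad T_1\subseteq\HH(\psi_0+u^D)\setminus\HH(\psi_0+u^A).
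\end{equation}
Lemma \ref{lem identity} becomes
\begin{equation}\label{eqn identity}
[T_0]+[T_1]=\alpha\sum_{X\in\Pi_{\psi_0+u^A}}\epsilon_X(u^A)[X]+\beta\,[\Pi_{\psi_0+u^D}].
\end{equation}

\begin{lemma}\label{lem exchange}
Suppose further that $\Pi_{\psi_0+u^A}\subseteq\HH(\psi_0+u^A)$ and $\Pi_{\psi_0+u^D}\subseteq\HH(\psi_0+u^D)$. Then:
\begin{enumerate}
\item $T_0\subseteq\Pi_{\psi_0+u^A}$ and $T_1\subseteq\Pi_{\psi_0+u^D}$;
\item $\Pi_{\psi_0+u^D}\cap\HH(\psi_0+u^A)\subseteq\Pi_{\psi_0+u^A}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eqn layers}, a member of $T_0$ or $T_1$ can occur in only one of the two terms on the right of \eqref{eqn identity}. A representation as in (2) does not occur on the left, so it must cancel on the right.
\end{proof}

\subsection{The induction}
The \emph{complexity} of $\psi$ is the pair $(h,m)$, where $h$ is the greatest height of a block of $\psi$ and $m$ is the number of blocks of that height, counted with multiplicity. We induct on the complexity in lexicographic order, for all ranks at once. By Proposition \ref{prop tempered}, we may assume that $h\geq2$ and that Theorem \ref{thm main} holds in smaller complexity.

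{\bf Step 1.} We show that, for every $\psi$ of complexity $(h,m)$, the packet $\Pi_\psi$ is a multiplicity-free subset of $\HH(\psi)$.

Choose $u$ of height $h-1$ with $u\up\subseteq\psi$, and let $\tau$ be the sum of the blocks in $\Omega(u)$. Then $\psi+2\tau=\psi_0+u^A$ for a parameter $\psi_0$ containing $\tau$. The parameters $\psi_0$, $\psi_0+u^D$ and $\psi_0+2u^D$ have smaller complexity. We claim that
\begin{equation}\label{eqn D packet}
\Pi_{\psi_0+u^D}=T_1\sqcup Q,\qquad\text{where }Q=\HH(\psi_0+u^A)\cap\HH(\psi_0+u^D).
\end{equation}
The right side is contained in the left by \eqref{eqn layers} and induction. Let $X\in\Pi_{\psi_0+u^D}\setminus Q$, so that $e_u^+(X)=1$. By Proposition \ref{prop saturated}(3), the bottom layer $Z$ of $u^+\rtimes X$ lies in $\HH(\psi_0+2u^D)$, and $e_u^+(Z)=1$ for this parameter. By induction and Theorem \ref{thm Arthur}(2), $Z=u^D\rtimes\pi$ for some $\pi\in\Pi_{\psi_0}$, and then $e_u^+(\pi)=1$. Let $X'\in T_1$ be the bottom layer of $u^+\rtimes\pi$. By Proposition \ref{prop saturated}(2), $Z$ is also the bottom layer of $u^+\rtimes X'$, and hence $X\cong X'$. This proves \eqref{eqn D packet}.

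Now \eqref{eqn identity} reads
\[
\alpha\sum_{X\in\Pi_{\psi_0+u^A}}\epsilon_X(u^A)[X]=[T_0]+(1-\beta)[T_1]-\beta[Q].
\]
By \eqref{eqn LIR}, there is no cancellation on the left. We show that $\beta=1$. A member of the $L$-packet of $\psi_0$ has level $0$ at $u$ by Lemma \ref{lem formal}(1), so there is some $X_0\in T_0$. Let $X_1$ be a member of the $L$-packet of $\psi_0+u^D$. With respect to $\psi_0+u^A$, we have $e_u^-(X_0)=0$ and $e_u^-(X_1)=1$. If $\beta=-1$, then both occur with positive coefficient, so $\epsilon_{X_0}(u^A)=\epsilon_{X_1}(u^A)$. This contradicts \eqref{eqn LIR} and Lemma \ref{lem signs}(1).

Thus $\Pi_{\psi+2\tau}=T_0\sqcup Q$ is a multiplicity-free subset of $\HH(\psi+2\tau)$. By Theorem \ref{thm Arthur}(2) and Lemma \ref{lem formal}(2) and (3), $\Pi_\psi$ is a multiplicity-free subset of $\HH(\psi)$. This completes Step 1.

{\bf Step 2.} Let $\psi$ have complexity $(h,m)$ and let $\pi\in\HH(\psi)$. We show that $\pi\in\Pi_\psi$.

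Write $\psi=\phi_\pi+\sum c_v\partial v$, where $c_v\in\{0,1\}$ by Lemma \ref{lem formal}(1). Write $\phi_\pi$ as in \eqref{eqn L-param}, with $i=1,\dots,k$, and let $\pi_0\in\Pi_{\phi_0}$ be the tempered part of the Langlands data of $\pi$. By Lemma \ref{lem height}, the $u_i$ and the $v$ with $c_v=1$ have height less than $h$. Choose a sum $\tau'$ of good blocks, whose support is the union of the sets $\Omega(u_i)$ and $\Omega(v)$ for these blocks, such that
\[
\tau'\supseteq\sum_i u_i^D+\sum_v c_v\,v^D.
\]
Put $\tau=\tau'+\sum_i u_i\dn$. Its support is closed, and its blocks have height less than $h$. Let $\Sigma$ be a Langlands constituent of $\tau\rtimes\pi$. Then $\Sigma\in\HH(\psi+2\tau)$.

The merged Langlands data of $\tau\rtimes\pi$ and of $u_k^+\times\dots\times u_1^+\times\tau'\rtimes\pi_0$ are the same. By Lemma \ref{lem Langlands}(3), there are irreducible representations $X_0,\dots,X_k=\Sigma$ such that $X_0\subseteq\tau'\rtimes\pi_0$ and $X_i$ is a constituent of $u_i^+\rtimes X_{i-1}$. We have $X_0\in\Pi_{\psi^{(0)}}$, where $\psi^{(0)}=\phi_0+2\tau'$. By Lemma \ref{lem height}, every parameter in the rest of the proof has complexity at most $(h,m)$. So Step 1 and induction allow us to apply Lemma \ref{lem exchange}.

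Part (1) of that lemma gives $X_i\in\Pi_{\psi^{(i)}}$, where $\psi^{(i)}$ is either $\psi^{(i-1)}+u_i^A$ or $\psi^{(i-1)}+u_i^D$. Then
\[
\psi+2\tau=\psi^{(k)}+\sum_v c_v'\,\partial v,
\]
where $c_v'-c_v$ counts the indices $i$ with $u_i=v$ for which the second case occurs. Pass from $\psi^{(k)}$ to $\psi+2\tau$ by adding one $\partial v$ at a time. By the choice of $\tau'$, each step replaces $\psi_0+v^D$ by $\psi_0+v^A$ for a parameter $\psi_0\supseteq\tau'$. Since $\Sigma$ lies in $\HH$ for the first and last parameters, it does so for all the intermediate ones, by Lemma \ref{lem formal}(1). Part (2) of Lemma \ref{lem exchange} now gives $\Sigma\in\Pi_{\psi+2\tau}$.

Thus $\Sigma\subseteq\tau\rtimes\pi'$ for some $\pi'\in\Pi_\psi\subseteq\HH(\psi)$. By Corollary \ref{cor cancellation}, $\pi\cong\pi'$. This completes the proof of Theorem \ref{thm main}. \qed

\begin{proof}[Proof of Theorem \ref{thm intersection}]
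By \S\ref{sec reduction}, every member of $\Psi(\pi)$ is of good parity. As $\pi$ is unitary, it is adapted to $\phi_\pi$ by Lemma \ref{lem Langlands}(1). By Lemma \ref{lem adapted}, condition (1) of Theorem \ref{thm main} says that $\psi=\phi_\pi+\sum c_u\partial u$. By Lemma \ref{lem formal}(1), we then have $I_u(\pi)=[c_u-p_u^+(\pi),\,c_u+p_u^-(\pi)]$. Condition (2) says that this interval is contained in $[0,1]$.
\end{proof}

\section{The most tempered parameter and proof of Theorem \ref{thm max}}\label{sec max}

For $Y\in\HH(\psi)$, put
\[
\FF(Y)=\{u \ | \ e_u^-(Y)=1\}.
\]
If $\psi=\phi_Y+\sum c_u\partial u$, then $c_u=1$ for all $u\in\FF(Y)$, so this set is finite. For $\pi\in\Pi_\psi$, we have $\psi^{max}(\pi)=\psi-\sum_{u\in\FF(\pi)}\partial u$. The difficulty is to show that this has no negative multiplicities. Note that the multiplicity of $x$ in $\partial u$ is $1$ if $u\subseteq x^A$, is $-1$ if $u\subseteq x^D$, and is $0$ otherwise.

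\subsection{Positivity at one block}

\begin{lemma}\label{lem local positivity}
Let $x$ be a good block. Suppose that $Y\in\HH(\psi)$ is $w$-scalar for every good block $w$ at distance at most two from $x$. Then $x$ has nonnegative multiplicity in $\psi-\sum_{u\in\FF(Y)}\partial u$.
\end{lemma}

\begin{proof}
Replace $\psi$ by this virtual parameter, and let $m$ be the multiplicity of $x$ in it. Now $e_u^-(Y)=0$ for all $u$. By Lemmas \ref{lem formal} and \ref{lem signs}(1), we have the following.
\begin{enumerate}
\item[$(*)$] Let $u,v_1,\dots,v_r$ be neighbors of $x$. Then $e_u^-$ is even for every nonzero subquotient of $v_1^+\times\dots\times v_r^+\rtimes Y$, with respect to $\psi+\sum v_i^A$.
\end{enumerate}
By \eqref{eqn factor2} and Lemma \ref{lem R}(1), $N_\psi(s,x^A,Y)$ and $N_\psi(s,x^D,Y)$ are holomorphic at $s=\frac12$. The second is also nonzero there. Indeed, its image is obtained by taking the layer $\mathrm{gr}^0$ for each $v\subseteq x^D$ in turn. At each stage the levels at $v$ lie in $[0,1]$ and $e_v^-$ is even by $(*)$, so this layer is nonzero.

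Consider the operator
\[
\mathcal N(z)=N_\psi(\tfrac12+z,x^-\times x^+,Y)=N_\psi(z,x,Y)\circ R(x\nu^z,x\nu^{-1-z})\circ N_\psi(1+z,x,Y).
\]
At $z=0$, its source has the subrepresentation $x^A\nu^{1/2}\rtimes Y$, with quotient $x^D\nu^{1/2}\rtimes Y$. Let $a$ and $d$ be the orders of vanishing of the operators induced on these two pieces. We have just seen that $a\geq0$.

Let $Tz^k$ be the leading term of $N_\psi(1+z,x,Y)$. Since $Y$ is $x$-scalar, the coefficient of $z^k$ in $\mathcal N(z)$ is a nonzero multiple of $R(x,x\nu^{-1})\circ T$. Its image lies in the subrepresentation $x^A\nu^{-1/2}\rtimes Y$ of the target. Hence $d\geq k+1$.

By Lemma \ref{lem sandwich}(1), $T$ does not kill $x^A\nu^{1/2}\rtimes Y$. If $R(x,x\nu^{-1})\circ T$ killed it, then $x^A\nu^{1/2}\rtimes Y$ and $x^D\nu^{1/2}\rtimes Y$ would have a common constituent. By $(*)$, its invariant $e^-_{x\up}$ would be even with respect to both $\psi+x^A\otimes S_2$ and $\psi+x^D\otimes S_2$. This is impossible, because these parameters differ by $\partial x\up+\partial x\dn$. Hence $a=k$, and so $d\geq1$.

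On the other hand, $d$ is the order of the pole at $s=\frac12$ of the quotient of the normalizing factors for $x^A$ and $x^D$. By Lemma \ref{lem factors} and \eqref{eqn plethysm}, $d=m+m'$, where $m'$ is the multiplicity of $1\otimes S_2$ in $\mathbf r(x)\otimes(S_2+\varrho)$. The representation $\mathbf r(x)\subseteq x\otimes x$ involves only $S_c$ with $c$ odd. It contains $1\otimes S_3$ at most once, and it has no invariants because $x$ is good. So $m'\leq1$, and therefore $m\geq0$.
\end{proof}

\begin{lemma}\label{lem flip}
Let $\pi\in\Pi_\psi$. Let $\tau$ be a multiplicity-free sum of good blocks containing all those at distance at most two from $x$, and let $Y$ be an irreducible summand of $\tau\rtimes\pi$. Suppose that $x$ has negative multiplicity in $\psi-\sum_{u\in\FF(Y)}\partial u$. Then:
\begin{enumerate}
\item there is an irreducible summand $Y'$ of $\tau\rtimes\pi$ such that, among the blocks $u$ with $u^A\subseteq\tau$, the sets $\FF(Y)$ and $\FF(Y')$ differ exactly in the blocks of $x^A$;
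\item no block of $x^D$ lies in $\FF(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $\FF(Y)$ is taken with respect to $\psi+2\tau$. Since $\pi$ is unitary, $Y\subseteq x\rtimes Y_1$ for an irreducible summand $Y_1$ of $(\tau-x)\rtimes\pi$. By Lemma \ref{lem formal}(4), $Y_1$ is $w$-scalar for all $w\subseteq\tau-x$. Suppose that it is also $x$-scalar. Then $\FF(Y_1)$ and $\FF(Y)$ contain the same neighbors of $x$, by Lemma \ref{lem signs}(1). As $x$ has the same multiplicity in $\psi+2(\tau-x)$ as in $\psi$, this contradicts Lemma \ref{lem local positivity}.

So $K(x,Y_1)$ has two eigenvalues. Hence some summand $Y'$ of $x\rtimes Y_1$ satisfies $K(x,Y')=-K(x,Y)$, while $K(w,Y')=K(w,Y)$ for the other $w\subseteq\tau$. Now (1) follows from Lemma \ref{lem signs}(1). If a block $u$ of $x^D$ were in $\FF(Y)$, then Lemma \ref{lem signs} would give $e_u^-(Y')=1$ and $e_u^+(Y')=0$, which is absurd.
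\end{proof}

\subsection{Proof of Theorem \ref{thm max}}

\begin{prop}\label{prop raise}
If $\pi\in\Pi_\psi$ and $\FF(\pi)\neq\emptyset$, then $\psi-\sum_{u\in S}\partial u$ belongs to $\Psi(\pi)$ for some nonempty finite set $S$.
\end{prop}

\begin{proof}
For bad blocks $u,u'$, write $u\rightarrow u'$ if $u'\subseteq(u\dn)^D$, or equivalently $u\subseteq(u'{}\up)^D$. Each arrow lowers the height by one. Write $\psi=\phi_\pi+\sum_{u\in C}\partial u$, and let $\overline C$ be the finite set of blocks reached from $C$ by following zero or more arrows. Let $\tau$ be a multiplicity-free sum of good blocks, with closed support, containing all good blocks at distance at most three from $\overline C$. Below, $Y$ runs over the irreducible summands of $\tau\rtimes\pi$. Fix $u_0\in\FF(\pi)$, and note that $u_0\in\FF(Y)$ for every $Y$.

{\bf Step 1.} We find a summand $Y$ and a path $\Gamma=(v_0\rightarrow\dots\rightarrow u_0)$ in $\FF(Y)$ such that $v_0\up\subseteq\psi$.

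Let $U(Y)$ be the set of blocks from which there is a path to $u_0$ inside $\FF(Y)$. A Langlands constituent $Y$ has $\FF(Y)\subseteq C$. Among all $Y$ with $U(Y)\subseteq C$, choose one with $U(Y)$ minimal. Let $v_0\in U(Y)$ have maximal height, and put $x=v_0\up$. Then no block of $x^D$ lies in $\FF(Y)$. If $x\not\subseteq\psi$, then Lemma \ref{lem flip} applies. It removes $v_0=x\dn$ from $\FF(Y)$ and possibly adds $x\up$. There is no path from $x\up$ to $u_0$ in $\FF(Y')$, since its second block would lie in $x^D$. So $U(Y')\subsetneq U(Y)$, a contradiction. This completes Step 1.

{\bf Step 2.} For $Y$ with $\Gamma\subseteq\FF(Y)$, let $S(Y)\subseteq\overline C$ be the set of blocks reached from $v_0$ by a path inside $\FF(Y)$. List the numbers of elements of $S(Y)$ of each height, starting from the greatest height, and choose $Y$ for which this list is lexicographically smallest. We show that
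\[
\psi^*=\psi-\sum_{u\in S(Y)}\partial u
\]
has no negative multiplicities.

Suppose that $x$ has negative multiplicity. If $x\dn\in S(Y)$, then either $x\dn=v_0$ and $x\subseteq\psi$, or a predecessor of $x\dn$ in $S(Y)$ is a block of $x^D$. In both cases, the contribution $-1$ from $x\dn$ is compensated. So we must have $x\up\in S(Y)$. Consequently, every block of $x^D$ which lies in $\FF(Y)$ lies in $S(Y)$. Thus $x$ also has negative multiplicity in $\psi-\sum_{u\in\FF(Y)}\partial u$.

Let $Y'$ be given by Lemma \ref{lem flip}. By part (2) of that lemma, $\Gamma$ contains no block of $x^D$. So $x\up$ could lie on $\Gamma$ only as its last block $u_0$, which is excluded because $u_0\in\FF(Y')$. Similarly, $x\dn$ could lie on $\Gamma$ only as its first block $v_0$, which is excluded because $x\up\in S(Y)$ is no higher than $v_0$. Hence $\Gamma\subseteq\FF(Y')$. The set $S(Y')$ agrees with $S(Y)$ above the height of $x\up$, and has one element fewer at that height. This contradicts the choice of $Y$ and completes Step 2.

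Since $S(Y)\subseteq\FF(Y)$, we have $Y\in\HH(\psi^*+2\tau)$. By Theorems \ref{thm main} and \ref{thm Arthur}(2), $Y\subseteq\tau\rtimes\pi^*$ for some $\pi^*\in\Pi_{\psi^*}$. Corollary \ref{cor cancellation} gives $\pi\cong\pi^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm max}]
Choose $\psi=\phi_\pi+\sum c_u\partial u$ in $\Psi(\pi)$ with $\sum c_u$ minimal. By Proposition \ref{prop raise}, $\FF(\pi)$ is empty. That is, $c_u=p_u^+(\pi)$ for every $u$, so $\psi=\psi^{max}(\pi)$. The description of $\Psi(\pi)$ now follows from Theorem \ref{thm intersection}.
\end{proof}

We finish with one example over each kind of field.

\begin{exmp}
Let $F$ be $p$-adic, and write $(a,b)$ for the block $1\otimes S_a\otimes S_b$. Let $\pi$ be the supercuspidal representation of $\Sp_8(F)$ with $\phi_\pi=(1,1)+(3,1)+(5,1)$. Then $\psi^{max}(\pi)=\phi_\pi$. Consider the six bad blocks
\[
u_1=(2,1),\ u_2=(4,1),\ u_3=(1,2),\ u_4=(3,2),\ u_5=(2,3),\ u_6=(1,4).
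\]
The sum $\phi_\pi+\sum_{i\in S}\partial u_i$ has no negative multiplicities exactly when $S$ is one of
\begin{gather*}
\emptyset,\quad\{1\},\quad\{2\},\quad\{1,3\},\quad\{1,2,4\},\quad\{2,4,5,6\},\\
\{1,2,3,4,5\},\quad\{1,2,4,5,6\},\quad\{1,2,3,4,5,6\}.
\end{gather*}
These are the nine parameters in the last example of \cite{Haz24}. For instance, $S=\{1,2,4\}$ gives $(3,3)$.
\end{exmp}

\begin{exmp}
Let $\pi$ be the holomorphic limit of discrete series of $\Sp_4(\R)$ with lowest $K$-type $\det^2$. Then $\phi_\pi=\delta_2+1+1+\sgn$. The parameters to which $\pi$ is adapted are $\phi_\pi$ and
\begin{align*}
\psi_1&=\phi_\pi+\partial\delta_1=\delta_1\otimes S_2+1,\\
\psi_2&=\psi_1+\partial(\sgn\otimes S_2)=\sgn\otimes S_3+\sgn+1,\\
\psi_3&=\psi_1+\partial(1\otimes S_2)=1\otimes S_3+1+1.
\end{align*}
We have $\pi\in\Pi_{\psi_2}$ by \cite{MR21}, so Theorem \ref{thm intersection} forces $\pi\in\Pi_{\psi_1}$. The packet $\Pi_{\psi_3}$ consists of the summands of $1\rtimes 1_{\SL_2(\R)}$, which does not contain the $K$-type $\det^2$. Thus $\Psi(\pi)=\{\phi_\pi,\psi_1,\psi_2\}$. The parameters $\psi_2$ and $\psi_3$ have the same restriction to $\BC^\times\times\SL_2(\BC)$. Theorem \ref{thm intersection} separates them by the behavior of $N_{\phi_\pi}(s,u,\pi)$ at $s=-\frac12$, which is holomorphic for $u=\sgn\otimes S_2$ and has a pole for $u=1\otimes S_2$.
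\end{exmp}

\end{document}
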